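\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\EE{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\bP{{\mathbf P}}
\def\scrD{{\mathcal D}}
\def\scrE{{\mathcal E}}
\def\scrV{{\mathcal V}}
\def\fh{{\mathfrak h}}
\def\ee{\mathrm{e}}
\def\ii{\mathrm{i}}
\def\dd{\mathrm{d}}
\def\one{\mathbf{1}}
\def\eps{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\Op{\operatorname{Op}}
\def\Tr{\operatorname{Tr}}

\title[Long-time derivation of the Boltzmann equation]{Long-time derivation of the Boltzmann and Wang Chang--Uhlenbeck equations from a quantum gas with vanishing decoherence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The nonlinear Boltzmann equation with quantum cross sections is the standard description of a dilute molecular gas, and obtaining it from the many-body Schr\"odinger equation is an old problem. We derive it in the low-density limit for a gas in $\RR^3$ subject to a decoherence whose strength tends to zero, possibly as a power of the interaction range. The convergence holds on every time interval on which the Boltzmann equation has a solution in a weighted supremum norm. Neither the data nor the potential need be small, and the initial wave packets may be placed deterministically. The particles may have internal energy levels, in which case the limit is the Wang Chang--Uhlenbeck equation with the exact inelastic cross sections. Earlier work in this scaling identified the limit of a subseries of the perturbation expansion, for short times and small potentials.
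\end{abstract}

\maketitle

\section{Introduction}

A dilute quantum gas consists of $N\sim\eps^{-2}$ particles in a region of $\RR^3$ of unit size, interacting through a pair potential whose range $\eps$ is comparable to their de Broglie wavelength. The mean free path is then of order one, while each collision remains a quantum process. As $\eps\to0$ the phase space density is expected to solve the nonlinear Boltzmann equation with the full quantum cross section \cite{ESY,Spohn}. For molecules with internal energy levels the corresponding equation was proposed by Wang Chang and Uhlenbeck \cite{WCU}.

For classical particles, Lanford \cite{Lanford} derived the Boltzmann equation for a fraction of the mean free time. Deng, Hani and Ma \cite{DHM} reached the whole lifespan of a regular solution for hard spheres, and their theorem has since been extended to short-range potentials \cite{DJW,OpenAI}. Much less is known for quantum particles. In the low-density limit, Benedetto, Castella, Esposito and Pulvirenti \cite{BCEP} showed, for small potentials and short times, that a subseries of the perturbation expansion converges to the expected solution. The remaining terms were not controlled. In the weak-coupling limit there is a term-by-term result \cite{BCEP2}, and there are derivations which assume quasifreeness \cite{ESY} or regularity \cite{ChenHolmer} of the evolved state. Unconditional results concern the first collisional correction in certain scaling windows \cite{CardenasChen,ChenHott}, equilibrium time correlations \cite{MNST}, and the linear problem of one particle among fixed random scatterers \cite{EngErdos}.

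One way to make such problems accessible is to add a noise which disappears from the limit equation, as Olla, Varadhan and Yau \cite{OVY} did for the Euler equations. For one quantum particle, Castella \cite{Castella} and Griffin \cite{Griffin} obtained the linear Boltzmann equation by damping the off-diagonal entries of the density matrix. The damping ends each collision after a long but microscopic time. The scatterers are then seen only through their density, and the full $T$-operator is recovered as the damping is removed. We use this device in discrete time, where it is a form of Pauli's repeated randomisation of phases \cite{Pauli}, and obtain the nonlinear, spatially inhomogeneous equation on the whole lifespan of its solution. Long-time results are known for classical systems in which the collisions are drawn at random from a prescribed kernel \cite{CDPP,Rezakhanlou}. Here the noise acts on each particle separately and does not depend on the potential, so the collisions are produced by the Schr\"odinger equation alone.

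The difficulty absent from \cite{Castella,Griffin} is that the scatterers are now the other particles, whose density and speeds are not known in advance. An expansion in collision histories can only be expected to converge for a short time. We instead (i) realise the damping as a measurement, so that the evolution can be stopped when an a priori bound fails; (ii) compute the mean and bound all moments of a single step, by switching off the interactions of selected particles; and (iii) use the stability of the Boltzmann equation to show that the stopping time is not reached.

We now describe the model. Each particle has $L\geq1$ internal levels with energies $0=E_1\leq\dots\leq E_L$, and we put $\mathsf E=\operatorname{diag}(E_1,\dots,E_L)$. As in \cite{BCEP}, the particles obey Maxwell--Boltzmann statistics. The Schr\"odinger equation on $L^2(\RR^3;\CC^L)^{\otimes N}$ is $\ii\eps\partial_t\psi=H\psi$, where
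\begin{equation}\label{H}
H=\sum_{j=1}^N\Big(-\frac{\eps^2}{2}\Delta_{x_j}+\mathsf E_j\Big)+\sum_{i<j}V_{ij}\Big(\frac{x_i-x_j}{\eps}\Big).
\end{equation}
The potential $V$ is smooth, even and supported in the unit ball $B$. Its values are real symmetric matrices on $\CC^L\otimes\CC^L$ which commute with the exchange of the two factors.

The relative motion of two particles is governed by
\[
\fh=\fh_0+V,\qquad \fh_0=-\Delta+\mathsf E\otimes1+1\otimes\mathsf E .
\]
Writing $R_0(\zeta)=(\fh_0-\zeta)^{-1}$, we assume that
\begin{equation}\label{regular}
1+\one_BR_0(E+\ii0)V\ \text{ is invertible on }L^2(B;\CC^L\otimes\CC^L)\text{ for every }E\geq0 .
\end{equation}
This is the usual exclusion of embedded eigenvalues and threshold resonances. Bound states of negative energy are allowed. If $L=1$ the condition is automatic for $E>0$ \cite{Agmon}. It then holds for every $V\geq0$, and for any $V$ it holds for all multiples $gV$ with $g$ outside a discrete set. For general $L$ it is an open condition which holds, for example, when $V$ is small.

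To keep the notation light, every velocity $v$ carries a level $a$, every relative momentum $k$ carries a pair of levels $(a,a_*)$, and integrals include the sums over these labels. Put $e_k(y)=\ee^{\ii k\cdot y}|a,a_*\ra$ and $E(k)=|k|^2+E_a+E_{a_*}$. The $T$-operator is $T(\zeta)=V-V(\fh-\zeta)^{-1}V$, and the collision kernel is
\begin{equation}\label{kernel}
\Sigma(k,l)=(2\pi)^{-2}\,\big|\la e_l,T(E(k)+\ii0)e_k\ra\big|^2\,\delta\big(E(l)-E(k)\big).
\end{equation}
The limit equation is
\begin{equation}\label{boltzmann}
(\partial_t+v\cdot\nabla_x)f=Q(f,f),
\end{equation}
where
\begin{equation}\label{Q}
Q(f,g)(x,v)=\iint\Sigma(k,l)\big[f(x,v')g(x,v_*')-f(x,v)g(x,v_*)\big]\,\dd l\,\dd v_* .
\end{equation}
Here $k=\frac12(v-v_*)$ carries the levels of $v$ and $v_*$, while $v'=\frac12(v+v_*)+l$ and $v_*'=\frac12(v+v_*)-l$ carry the two levels of $l$. This is the Wang Chang--Uhlenbeck equation. For $L=1$ it is the Boltzmann equation, and $\Sigma(k,l)\dd l$ is $|v-v_*|$ times the quantum differential cross section. We consider mild solutions in the space
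\[
X=\{f:\ \la v\ra^4f\text{ is continuous and vanishes at infinity}\},\qquad\|f\|_X=\sup\,\la v\ra^4|f|,
\]
where $\la v\ra=(1+|v|^2)^{1/2}$. Proposition \ref{prop:Q} shows that $Q$ is bounded on $X$. Hence every datum in $X$ has a unique solution, which continues as long as its norm stays bounded.

For a phase space point $z=(x,v)$ with level $a$, define the coherent state
\[
\varphi_z(x')=(\pi\eps)^{-3/4}\exp\Big(-\frac{|x'-x|^2}{2\eps}+\frac{\ii v\cdot x'}{\eps}\Big)|a\ra .
\]
For a configuration $Z=(z_1,\dots,z_N)$ put $\psi_Z=\varphi_{z_1}\otimes\dots\otimes\varphi_{z_N}$. The decoherence is the channel
\begin{equation}
\scrD\rho=(2\pi\eps)^{-3N}\int\la\psi_Z,\rho\,\psi_Z\ra\,|\psi_Z\ra\la\psi_Z|\,\dd Z .
\end{equation}
It convolves the Wigner function with a Gaussian of variance $\eps$ in each variable, and deletes the entries which are off-diagonal in the levels. Spatial coherence is thus damped beyond the distance $\sqrt\eps$, which is much longer than the range of the potential. We apply $\scrD$ at intervals $h=\eps\tau$, so that the state at time $nh$ is given by
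\begin{equation}\label{evolution}
\rho_{n+1}=\scrD\big(\ee^{-\ii\tau H}\rho_n\ee^{\ii\tau H}\big),\qquad\rho_0=|\psi_{Z^0}\ra\la\psi_{Z^0}| .
\end{equation}
The variance added in unit time is $1/\tau$, and this is the strength of the noise. If $\scrD$ is read as a measurement, its outcomes are random configurations $Z^1,Z^2,\dots$. We compare $f$ with their smoothed empirical densities
\begin{equation}\label{F}
F[Z](x,v)=\eps^2\sum_{j=1}^NG_{\eps/2}(x-x_j)\,G_{\eps/2+\eta^2}(v-v_j)\,\one[a=a_j],
\end{equation}
where $G_s$ is the centred Gaussian density on $\RR^3$ with covariance $sI$.

\begin{thm}\label{theorem}
There is an absolute constant $\delta>0$ such that the following holds with $\eta=\eps^{100\delta}$. Assume \eqref{regular}, let $t_*>0$, and let $f\in C([0,t_*];X)$ be a mild solution of \eqref{boltzmann}. Let $\eps\to0$ and $\tau\to\infty$ with $\tau\leq\eps^{-\delta}$. Let $Z^0$ be any configurations of $N=O(\eps^{-2})$ points such that
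\begin{equation}\label{initial}
\max_j\,(|x_j|+|v_j|)\leq\eps^{-\delta},\qquad\|F[Z^0]-f(0)\|_X\to0 .
\end{equation}
Then there are numbers $\kappa_\eps\to0$ such that, for every $q$,
\begin{equation}\label{main}
\PP\Big(\max_{nh\leq t_*}\|F[Z^n]-f(nh)\|_X>\kappa_\eps\Big)=O(\eps^q).
\end{equation}
Moreover, for all $b_1,\dots,b_s\in C_c^\infty$, uniformly for $nh\leq t_*$,
\begin{equation}\label{chaos}
\eps^{2s}\sum_{j_1,\dots,j_s\ \mathrm{distinct}}\Tr\big(\rho_n\Op(b_1)_{j_1}\cdots\Op(b_s)_{j_s}\big)-\prod_{i=1}^s\int b_i(z)f(nh,z)\,\dd z\to0,
\end{equation}
where $\Op(b)$ is the Weyl quantisation of $b$ with Planck constant $\eps$.
\end{thm}

Note that $t_*$ may be any number of mean free times, and that no independence is asked of the initial points. Condition \eqref{initial} is easy to meet. Suppose that $f(0)\geq0$ has finite moments of all orders, and sample $\lfloor\eps^{-2}\int f(0)\rfloor$ points independently from the normalised density. Each summand in \eqref{F} is $O(\eps^{1/2}\eta^{-3})$, so Bernstein's inequality on a fine net gives \eqref{initial} in probability. We stress that the theorem concerns the evolution \eqref{evolution}. It makes no claim about the isolated gas, or about Bose and Fermi statistics.

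In Section 2 we rewrite \eqref{evolution} as a Markov chain and describe the configurations on which it can be controlled. In Section 3 we show that distant particles decouple during one step. Section 4 is the core of the paper: we compute the mean of one step, bound its fluctuations, and identify the limit of the collision operator as $\tau\to\infty$. In Section 5 we sum over the steps and prove Theorem \ref{theorem}.

\section{Reducing to a Markov Chain}

By induction, $\rho_n=\EE|\psi_{Z^n}\ra\la\psi_{Z^n}|$, where $Z^n$ is the Markov chain with transition density
\[
(2\pi\eps)^{-3N}\big|\la\psi_{Z'},\ee^{-\ii\tau H}\psi_Z\ra\big|^2 .
\]
Let $P_s$ denote convolution with $G_s(x)G_s(v)$, let $M$ denote convolution with $G_{\eta^2}$ in $v$, and put $\Phi_tu(x,v)=u(x-tv,v)$. These operators act on each level separately. We write $\la b,u\ra$ for the integral of a function $b$ against a density or measure $u$. The Wigner function of $\varphi_{z_j}$ is $W_j=P_{\eps/2}\delta_{z_j}$, and to a configuration $Z$ we attach
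\[
\mu=\eps^2\sum_j\delta_{z_j},\qquad w=P_{\eps/2}\mu=\eps^2\sum_jW_j,\qquad F=F[Z]=Mw .
\]
The anti-Wick operator
\[
A[b]=(2\pi\eps)^{-3}\int b(z)\,|\varphi_z\ra\la\varphi_z|\,\dd z=\Op(P_{\eps/2}b)
\]
satisfies $A[1]=1$ and $\|A[b]\|\leq\sup|b|$. One step of the chain, from $Z$ to $Z'$, is described by
\begin{equation}\label{onestep}
\EE\prod_{i\in I}b_i(z_i')=\Big\la\ee^{-\ii\tau H}\psi_Z,\ \prod_{i\in I}A[b_i]_i\ \ee^{-\ii\tau H}\psi_Z\Big\ra .
\end{equation}
In the absence of interaction, the Heisenberg evolution of $A[b]$ over one step is $\Op(\tilde b)$, where
\begin{equation}\label{btilde}
\tilde b=\Phi_{-h}P_{\eps/2}b .
\end{equation}

We use the scales
\begin{equation}
\lambda=\eps^{-\delta},\qquad1\leq\tau\leq\lambda,\qquad K=\lambda^3,\qquad\eta=\lambda^{-100},\qquad D=\lambda^{300},
\end{equation}
and always take $\eps$ small. A quantity is \emph{negligible} if it is $O(\eps^q)$ for every $q$. We write $\alpha\prec\beta$ if $|\alpha|\leq C\lambda^c\beta$ with an absolute exponent $c$. The constant $C$, but not $c$, may depend on the data of Theorem \ref{theorem} and on the order of a moment. Only finitely many exponents $c$ occur, and $\delta$ is chosen so that $\lambda^c\leq\eps^{-1/100}$ for all of them and $D^3\leq\eps^{-1/100}$. We fix a smooth function $\chi:\RR\to[0,1]$ which equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$.

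Call a configuration \emph{good} if
\begin{equation}\label{good}
\max_j|v_j|\leq K,\qquad\|F[Z]\|_X\leq1+\sup_{t\leq t_*}\|f(t)\|_X .
\end{equation}
For a good configuration $\int w\,\dd v=\int F\,\dd v\leq C$. Integrating over a ball of radius $2r$, we find that
\begin{equation}\label{count}
\#\{j:|x_j-x_0|\leq r\}\leq C\eps^{-2}r^3\qquad\text{for all }x_0\text{ and all }r\geq\sqrt\eps .
\end{equation}
A \emph{test function} is a real function $b(x,v)=\ee^{-|x-x_0|^2/2\sigma^2}\beta(v)$ such that
\begin{equation}\label{test}
\tfrac12\sqrt\eps\leq\sigma\leq\infty,\qquad\|\partial^\gamma\beta\|_{L^1}+\|\partial^\gamma\beta\|_{L^\infty}\leq C_\gamma\eta^{-3-|\gamma|}\quad\text{for all }\gamma .
\end{equation}
Until the end of Section 4, $Z$ is a good configuration and $\psi=\psi_Z$. All estimates are uniform in $Z$, in the particle labels and in the test function.

We pass to the microscopic variables $y_j=x_j/\eps$ and $p_j=-\ii\nabla_{y_j}$ in the wave function, and reserve $x_j,v_j$ for the centres of the packets. The kinetic energy becomes $\frac12|p_j|^2$ and the interaction becomes $V_{ij}(y_i-y_j)$. Under the probability measure $\bP$ with density $|\psi|^2$, the $y_j$ are independent. Their densities are bounded by $\eps^{3/2}$, and the sum of their densities is $\eps\int w(\eps y,v)\,\dd v$. Therefore
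\begin{equation}\label{edge}
\sup_y\bP(|y_j-y|\leq D)\leq CD^3\eps^{3/2},\qquad\sup_y\sum_j\bP(|y_j-y|\leq D)\leq CD^3\eps .
\end{equation}
Form a graph on the particles by writing $i\sim j$ when $i\neq j$ and $|y_i-y_j|\leq D$.

\begin{lem}\label{lem:isolated}
If $J$ is a set of $s$ particles, then
\[
\bP(\text{no particle of }J\text{ is isolated})\leq C_s(D^3\eps^{3/4})^s .
\]
\end{lem}

\begin{proof}
On this event choose a minimal set of edges covering $J$. Each of its edges has an endpoint in $J$ which lies on no other edge, so it is a disjoint union of stars whose leaves lie in $J$. A star with $m\geq1$ leaves and centre in $J$ covers $m+1\leq2m$ points of $J$, and has probability at most $(CD^3\eps^{3/2})^m$. For a star with $m$ leaves and centre outside $J$, the sum of the probabilities over all centres is at most $CD^3\eps\,(CD^3\eps^{3/2})^{m-1}$. In both cases each point of $J$ contributes a factor of at most $CD^3\eps^{3/4}$. Disjoint stars are independent, and the number of ways to arrange $J$ into stars depends only on $s$.
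\end{proof}

\section{Localising the Dynamics}

The Schr\"odinger equation has no maximal speed, so we first modify the kinetic energy at large momenta. Let $\vartheta$ be a real Schwartz function whose Fourier transform is supported in $B$ and is constant near the origin, with $\int\vartheta=1$. Put
\[
\omega=\vartheta*\big(\tfrac12|p|^2\chi(|p|/3K)\big).
\]
All moments of $\vartheta$ of positive order vanish, so $\omega(p)-\frac12|p|^2$ is negligible for $|p|\leq2K$. Also $|\omega|\leq CK^2$, and $\omega(p)$ acts in position space by convolution with a function which is supported in $B$ and bounded by $CK^5$. For a set $\scrE$ of pairs of particles define
\[
H_\scrE=\sum_j\big(\omega(p_j)+\mathsf E_j\big)+\sum_{\{i,j\}\in\scrE}V_{ij}(y_i-y_j),\qquad U_\scrE(s)=\ee^{-\ii sH_\scrE},\qquad U_\scrE=U_\scrE(\tau).
\]
We write $U$ when $\scrE$ contains all pairs, and $U_{ij}$ when it contains only $\{i,j\}$.

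\begin{prop}[The truncation is harmless]\label{prop:truncation}
For every $\scrE$, replacing $\omega(p)$ by $\frac12|p|^2$ changes $U_\scrE\psi$ by a vector of negligible norm. Moreover, outside an event of negligible probability, one step of the chain satisfies
\begin{equation}\label{jumps}
|x_j'-x_j|\leq\lambda\sqrt\eps,\qquad|v_j'-v_j|\leq\lambda^2\qquad\text{for all }j .
\end{equation}
\end{prop}

The reason is that a particle can gain a large momentum only if it has many neighbours. This is very unlikely at the start of the step, and under the truncated dynamics new neighbours cannot arrive from far away. The last statement is a bound of Lieb--Robinson type \cite{LR}, which we prove with the exponential weights of Combes and Thomas \cite{CT}.

\begin{lem}\label{lem:speed}
Let $d$ be one of the functions $|y_i-y_j|$ or $|y_i-y_0|$, where $y_0\in\RR^3$ is fixed. For all $\scrE$, $r\geq0$ and $|s|\leq\tau$,
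\[
\big\|\one[d\leq r]\,U_\scrE(s)\,\one[d\geq r+D/10]\big\|\leq\ee^{-D/20}.
\]
\end{lem}

\begin{proof}
The weight $\phi=\min\{(d-r)_+,D/10\}$ depends on at most two particles and is $1$-Lipschitz in each. It commutes with all of $H_\scrE$ except their kinetic energies, so $\|\ee^{-\phi}H_\scrE\ee^{\phi}-H_\scrE\|\leq CK^5$. Thus $\|\ee^{-\phi}U_\scrE(s)\ee^{\phi}\|\leq\ee^{CK^5\tau}$, and the norm in question is at most $\ee^{C\lambda^{16}-D/10}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:truncation}]
Fix $j$, put $m=\lceil\log(1/\eps)\rceil$, and write $\psi_s=U_\scrE(s)\psi$ for $0\leq s\leq\tau$. Let $\Omega_r$ be the set on which at least $m$ other particles lie within distance $r$ of $y_j$. By \eqref{edge}, $\bP(\Omega_D)\leq(CD^3\eps)^m$, which is negligible. Split $\Omega_{D/2}$ into at most $N^m$ pieces, on each of which $m$ specified particles lie within $D/2$ of $y_j$. On $\Omega_D^c$ one of these $m$ particles is further than $D$ from $y_j$. Lemma \ref{lem:speed} therefore gives
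\[
\|\one_{\Omega_{D/2}}U_\scrE(s)\one_{\Omega_D^c}\|\leq mN^m\ee^{-D/20},
\]
and it follows that $\one_{\Omega_{D/2}}\psi_s$ is negligible.

Let $\scrV$ be the sum of the interactions in $H_\scrE$ which involve $j$, and put
\[
\theta=\chi\Big(\frac1{2m}\sum_{i\neq j}\ee^{-\la y_i-y_j\ra}\Big).
\]
Then $\theta=1$ outside $\Omega_{D/2}$. By Duhamel's formula, $\psi_s$ differs negligibly from the evolution $\psi_s'$ obtained by replacing $\scrV$ with $\theta\scrV$. Every derivative of $V(y)$ or of $\ee^{-\la y\ra}$ is bounded by a multiple of $\ee^{-\la y\ra}$, so $\|\partial_{y_j}^\gamma(\theta\scrV)\|\leq C_\gamma m$. If $u$ is a component of $p_j-v_j$, we obtain
\[
\frac{\dd}{\dd s}\|u^q\psi_s'\|\leq\|[u^q,\theta\scrV]\psi_s'\|\leq C_q\,m\sum_{q'<q}\|u^{q'}\psi_s'\| .
\]
By induction $\|u^q\psi_s'\|\leq C_q(m\tau)^q$. Since $m\tau\leq\lambda^{3/2}$, we conclude that
\begin{equation}\label{tail}
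\one\big[|p_j-v_j|>\lambda^2/2\big]\psi_s\quad\text{is negligible.}
\end{equation}

The same computation without $\theta$ gives $\|\la p_j\ra^4\psi_s\|\leq\eps^{-C}$. With \eqref{tail} and the Cauchy--Schwarz inequality, this shows that $(\frac12|p_j|^2-\omega(p_j))\psi_s$ is negligible. Summing over $j$ and using Duhamel's formula proves the first claim.

By \eqref{onestep}, $v_j'$ is distributed as $p_j$ in the evolved state plus an independent Gaussian of covariance $\frac\eps2I$. The same is true of $x_j'$ and $\eps y_j$. Hence \eqref{jumps} follows from \eqref{tail}, from Lemma \ref{lem:speed} with $y_0=x_j/\eps$, and from the Gaussian decay of $\varphi_{z_j}$.
\end{proof}

\begin{prop}[Decoupling]\label{prop:decoupling}
Let $A$ be a product of boundedly many operators $A[c_i]_i$ on distinct particles. Suppose that each $c_i$ is a polynomial in a test function, of bounded degree and with coefficients $O(\eps^{-C})$. Let $\Omega$ be a set on which $|y_i-y_j|>D$ for every pair in the symmetric difference of $\scrE$ and $\scrE'$. Then
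\[
(U_\scrE^*AU_\scrE-U_{\scrE'}^*AU_{\scrE'})\one_\Omega
\]
has negligible norm.
\end{prop}

\begin{proof}
The kernel of $\Op(c)$ is $(2\pi)^{-3}\int c(\frac\eps2(y+y'),v)\ee^{\ii v\cdot(y-y')}\dd v$. Let $b$ be a test function and $m\geq1$. By \eqref{test} and integration by parts, the kernel of $A[b^m]$ is $O(\eta^{-3m}\la\eta(y-y')\ra^{-q})$ for every $q$. Since $D=\eta^{-3}$, Schur's test shows that each factor of $A$ moves its particle by at most $D/10$, up to a negligible operator.

There are at most $N^2$ pairs, so we may suppose that $\scrE$ and $\scrE'$ differ in one pair $\{i,j\}$. Write the difference as
\[
(U_\scrE^*-U_{\scrE'}^*)AU_\scrE+U_{\scrE'}^*A(U_\scrE-U_{\scrE'})
\]
and apply Duhamel's formula to both brackets. In each term, $V_{ij}$ is separated from $\one_\Omega$ by at most two propagators and one factor $A$. By Lemma \ref{lem:speed} these reduce $|y_i-y_j|$ by at most $2D/5$, up to a negligible operator. But $V_{ij}$ vanishes for $|y_i-y_j|>1$.
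\end{proof}

\section{Computing a Single Step}

A collision which lasts for the microscopic time $\tau$ is described by $\Theta=\ee^{\ii\tau\fh_0}\ee^{-\ii\tau\fh}-1$. Two applications of Duhamel's formula show that its kernel in momentum representation is $\Theta(l,k)=(2\pi)^{-3}\la e_l,\Theta e_k\ra$, where
\begin{equation}\label{Theta}
\begin{split}
\Theta e_k&=-\ii\int_0^\tau\ee^{\ii s(\fh_0-E(k))}g_k(s)\,\dd s,\\
g_k(s)&=Ve_k-\ii\int_0^sV\ee^{-\ii s'(\fh-E(k))}Ve_k\,\dd s' .
\end{split}
\end{equation}
The group $\ee^{-\ii s\fh}$ is uniformly bounded on each Sobolev space $H^q$. Thus $g_k(s)$ is supported in $B$, and $\|g_k(s)\|_{H^q}\leq C_q\tau\la k\ra^q$ and $\|\nabla_kg_k(s)\|_{H^q}\leq C_q\tau^2\la k\ra^{q+1}$ for $s\leq\tau$. It follows that
\begin{equation}\label{crude}
|\Theta(l,k)|+|\nabla\Theta(l,k)|\leq C_q\,\tau^3\la k\ra^{q+1}\la l\ra^{1-q}\qquad\text{for every }q .
\end{equation}
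Define
\[
\Sigma_\tau(k,l)=(2\pi)^3\tau^{-1}|\Theta(l,k)|^2,
\]
and let $Q_\tau=Q_\tau^+-Q_\tau^-$ be the operator \eqref{Q} with $\Sigma_\tau$ in place of $\Sigma$, split into its gain and loss terms. Since $V$ is real and even, $\fh$ commutes with complex conjugation in momentum representation. Hence $\ee^{-\ii\tau\fh}-\ee^{-\ii\tau\fh_0}$ has a symmetric kernel, and $\Sigma_\tau(k,l)=\Sigma_\tau(l,k)$. Exchanging $k$ and $l$ in the gain term gives
\begin{equation}\label{weak}
\la b,Q_\tau(f,g)\ra=\int f(x,v)g(x,v_*)\Sigma_\tau(k,l)\big[b(x,v')-b(x,v)\big]\,\dd l\,\dd v_*\,\dd v\,\dd x .
\end{equation}

\subsection{The Mean}

\begin{prop}[Mean of one step]\label{prop:mean}
For every test function $b$ and every particle $i$,
\begin{equation}\label{mean1}
\EE\,b(z_i')-\la\tilde b,W_i+hQ_\tau(W_i,w)\ra\prec\eps^{3/2}.
\end{equation}
If $\sigma<\infty$ and $\mu'$ is the empirical measure of $Z'$, then
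\begin{equation}\label{mean2}
\EE\la b,\mu'\ra-\la\tilde b,w+hQ_\tau(w,w)\ra\prec\sigma^3\eps^{3/2}.
\end{equation}
\end{prop}

The packet $\varphi_{z_i}$ overlaps with about $\eps^{-1/2}$ others. Nevertheless, in the position representation particle $i$ rarely has more than one neighbour, so the effects of the other particles simply add up. We begin with the effect of one of them.

\begin{lem}\label{lem:twobody}
Let $\phi=\varphi_{z_i}\otimes\varphi_{z_j}$ and $\tilde A=\Op(\tilde b)\otimes1$, and let $\Theta$ act in the relative coordinate. Then
\[
\big\la\phi,\big((1+\Theta)^*\tilde A(1+\Theta)-\tilde A\big)\phi\big\ra-\eps^2h\la\tilde b,Q_\tau(W_i,W_j)\ra\prec\eps^2 .
\]
\end{lem}

\begin{proof}
By Fourier transformation in $x$, the function $\tilde b$ is a superposition, with total weight at most one, of functions $\ee^{\ii\xi\cdot x}\beta_\xi(v)$, where $\beta_\xi=\ee^{\ii h\xi\cdot v}(G_{\eps/2}*\beta)$. It is enough to treat one of these, uniformly in $\xi$. We have $\beta_\xi\prec1$ and $\nabla\beta_\xi\prec1+\eps|\xi|$.

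Put $r=\eps\xi/2$. The quantisation of $\ee^{\ii\xi\cdot x}\beta_\xi(v)$ maps the momentum $p$ to $p+2r$ with the factor $\beta_\xi(p+r)$. In the variables $P=p_1+p_2$ and $k=\frac12(p_1-p_2)$, the operator $\tilde A\Theta+\Theta^*\tilde A+\Theta^*\tilde A\Theta$ therefore has the kernel $\delta(P-P'-\eps\xi)\,\Xi$, where
\begin{equation}\label{Xi}
\begin{split}
\Xi={}&\beta_\xi(\tfrac12P'+k)\,\Theta(k-r,k')+\beta_\xi(\tfrac12P'+k'+r)\,\overline{\Theta(k'+r,k)}\\
&+\int\beta_\xi(\tfrac12P'+l+r)\,\overline{\Theta(l+r,k)}\,\Theta(l,k')\,\dd l .
\end{split}
\end{equation}
Here $\beta_\xi$ is evaluated at the first level of the relative momentum in its argument.

Substitute $p_1,p_1'=v\pm\frac\eps2\xi_1$ and $p_2,p_2'=v_*\pm\frac\eps2\xi_2$. The unitary Fourier transform of a coherent state satisfies
\[
\overline{\hat\varphi_{z_i}(v+\tfrac\eps2\xi_1)}\,\hat\varphi_{z_i}(v-\tfrac\eps2\xi_1)=\check W_i(\xi_1,v):=\int\ee^{\ii\xi_1\cdot x}W_i(x,v)\,\dd x,
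\]
and $|\check W_i(\xi_1,v)|\leq\ee^{-\eps|\xi_1|^2/4}G_{\eps/2}(v-v_i)$. The expectation in the lemma becomes
\begin{equation}\label{twobody}
\eps^3\int\check W_i(\xi_1,v)\,\check W_j(\xi_2,v_*)\,\Xi\;\dd\xi_1\,\dd v\,\dd v_*,\qquad\xi_2=\xi-\xi_1 .
\end{equation}

Let $\Xi_0$ be the value of \eqref{Xi} at $r=0$, $P'=v+v_*$ and $k=k'=\frac12(v-v_*)$, with the same $\beta_\xi$. By \eqref{crude} with $q=9$,
\[
\Xi-\Xi_0\prec\eps(|\xi_1|+|\xi_2|)\big(1+|v|+|v_*|+\eps|\xi_1|+\eps|\xi_2|\big)^{21}.
\]
Since $|v_i|,|v_j|\leq K$, replacing $\Xi$ by $\Xi_0$ in \eqref{twobody} gives an error $\prec\eps^3\cdot\eps^{1/2}\cdot\eps^{-3/2}=\eps^2$.

Unitarity gives $\Theta+\Theta^*+\Theta^*\Theta=0$. All three kernels are continuous, so we may restrict this identity to the diagonal and obtain
\[
\Xi_0=(2\pi)^{-3}\tau\int\Sigma_\tau(k,l)\big[\beta_\xi(v')-\beta_\xi(v)\big]\,\dd l .
\]
Finally $\int\check W_i(\xi_1,v)\check W_j(\xi-\xi_1,v_*)\,\dd\xi_1=(2\pi)^3\int\ee^{\ii\xi\cdot x}W_i(x,v)W_j(x,v_*)\,\dd x$. The claim follows from \eqref{weak} and $\eps^3\tau=\eps^2h$.
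\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mean}]
Put $A=A[b]_i$ and define the self-adjoint operators
\[
\Delta_j=U_{ij}^*AU_{ij}-U_\emptyset^*AU_\emptyset,\qquad\Delta=U^*AU-U_\emptyset^*AU_\emptyset-\sum_{j\neq i}\Delta_j .
\]
By Proposition \ref{prop:decoupling}, $\Delta_j-\one[i\sim j]\Delta_j\one[i\sim j]$ is negligible. On the set where $i$ is isolated, the same proposition lets us remove all interactions of $i$, which turns $U^*AU$ into $U_\emptyset^*AU_\emptyset$. On the set where the connected component of $i$ is $\{i,j\}$, it turns $U^*AU$ into $U_{ij}^*AU_{ij}$. Hence $\Delta-\one_\Omega\Delta\one_\Omega$ is negligible, where $\Omega$ is the set on which the component of $i$ has at least three particles. Up to a negligible error,
\begin{equation}\label{three}
|\la\psi,\Delta\psi\ra|\leq2\|A\|\Big(\bP(\Omega)+\sum_{j\neq i}\bP(\Omega\cap\{i\sim j\})\Big)\leq C\|A\|(D^3\eps)^2\prec\eps^2 .
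\end{equation}
The second inequality holds by \eqref{edge}, because on $\Omega\cap\{i\sim j\}$ a third particle is adjacent to $i$ or to $j$.

By Proposition \ref{prop:truncation}, we may restore the true kinetic energy in each expectation making up $\la\psi,\Delta\psi\ra$. The first two become $\EE\,b(z_i')$ and $\la\tilde b,W_i\ra$, and $\la\psi,\Delta_j\psi\ra$ becomes the expectation in Lemma \ref{lem:twobody}. If $|x_i-x_j|>\lambda\sqrt\eps$, then $\bP(i\sim j)$ is negligible, and so are $\la\psi,\Delta_j\psi\ra$ and $\la\tilde b,Q_\tau(W_i,W_j)\ra$. By \eqref{count} the number of remaining $j$ is $\prec\eps^{-1/2}$, so the errors from Lemma \ref{lem:twobody} have sum $\prec\eps^{3/2}$. The term $j=i$ in $w$ contributes $\eps^2h\la\tilde b,Q_\tau(W_i,W_i)\ra\prec\eps^{3/2}$, by \eqref{crude} and \eqref{weak}. This proves \eqref{mean1}.

For $\sigma<\infty$ put
\begin{equation}\label{I}
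I=\{i:|x_i-x_0|\leq4\lambda\sigma\},\qquad\text{so that }|I|\prec\eps^{-2}\sigma^3 .
\end{equation}
If $i\notin I$, then all moments of $b(z_i')$ are negligible by \eqref{jumps}. The second term in \eqref{mean1} is negligible as well. Indeed, $\tilde b(x,v)$ is negligible for $|x-x_i|\leq\frac12\lambda\sqrt\eps$ and $|v|\leq\frac12\eps^{-1/2}$, while $W_i$ and $Q_\tau^\pm(W_i,w)$ have negligible mass elsewhere, by Gaussian decay and \eqref{crude}. Summing \eqref{mean1} over $I$ gives \eqref{mean2}.
\end{proof}

\subsection{The Fluctuations}

\begin{prop}[Moments of one step]\label{prop:moments}
For every test function $b$ with $\sigma<\infty$ and every integer $q\geq1$,
\[
\big\|\la b,\mu'\ra-\EE\la b,\mu'\ra\big\|_{L^{2q}}\prec\sigma^3\eps^{3/4}+\sigma^{3/2}\eps .
\]
\end{prop}

\begin{proof}
As above, only the particles in the set \eqref{I} matter. Put
\[
c_i=\la U_\emptyset\psi,A[b]_iU_\emptyset\psi\ra,\qquad Y_i=b(z_i')-c_i .
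\]
Consider a monomial $\prod_iY_i^{m_i}$ of degree $2q$, and let $J=\{i:m_i=1\}$. By \eqref{onestep} and Proposition \ref{prop:truncation}, its expectation is $\la\psi,U^*AU\psi\ra$ up to a negligible error, where $A=\prod_iA[(b-c_i)^{m_i}]_i$.

For $R\subset J$ let $\scrE(R)$ be the set of pairs which do not meet $R$. If $i\in R$, then particle $i$ evolves on its own under $U_{\scrE(R)}$. As $\psi$ is a product state, the expectation of $A$ then contains the factor $c_i-c_i=0$. Therefore
\[
\la\psi,U^*AU\psi\ra=\la\psi,\Delta\psi\ra,\qquad\text{where }\ \Delta=\sum_{R\subset J}(-1)^{|R|}U_{\scrE(R)}^*AU_{\scrE(R)} .
\]
For $i\in J$, pair each $R\not\ni i$ with $R\cup\{i\}$. Proposition \ref{prop:decoupling} shows that $\Delta\,\one[i\text{ is isolated}]$ is negligible. Since $\Delta$ is self-adjoint, $\Delta-\one_\Omega\Delta\one_\Omega$ is negligible, where $\Omega$ is now the event in Lemma \ref{lem:isolated}. We conclude that
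\[
\Big|\EE\prod_iY_i^{m_i}\Big|\leq C_q\,\eta^{-6q}(D^3\eps^{3/4})^{|J|}.
\]
In the expansion of $(\sum_{i\in I}Y_i)^{2q}$, at most $C_q|I|^{s+(2q-s)/2}$ terms have $|J|=s$. Hence
\[
\Big\|\sum_{i\in I}Y_i\Big\|_{L^{2q}}\leq C_q\,\eta^{-3}\big(|I|D^3\eps^{3/4}+|I|^{1/2}\big).
\]
Multiply by $\eps^2$ and use \eqref{I}. Subtracting the mean costs at most a factor of two.
\end{proof}

\subsection{The Limit $\tau\to\infty$}

The bound \eqref{crude} grows with $\tau$. To reach long times we need an estimate which does not, and this is the only place where \eqref{regular} is used.

\begin{prop}[Convergence of the collision operator]\label{prop:Q}
The operators $Q$ and $Q_\tau^\pm$ are bounded bilinear maps $X\times X\to X$, uniformly in $\tau\geq1$. As $\tau\to\infty$, $Q_\tau(f,f)\to Q(f,f)$ in $X$, uniformly for $f$ in compact subsets of $X$.
\end{prop}

We use two standard facts about $\fh_0$, which is a direct sum of shifted Laplacians on $\RR^3$. First, $\one_BR_0(\zeta)\one_B$ is compact, extends continuously in norm to $\operatorname{Im}\zeta\geq0$, and tends to zero as $|\zeta|\to\infty$. (Continuity is visible from the explicit kernel, and for the decay see \cite{Agmon}.) Second, the resulting uniform bound implies Kato's smoothing estimate \cite{Kato}: if each $g(s)$ is supported in $B$, then
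\begin{equation}\label{kato}
\Big\|\int_0^\tau\ee^{\ii s\fh_0}g(s)\,\dd s\Big\|^2\leq C\int_0^\tau\|g(s)\|^2\,\dd s,
\end{equation}
with $C$ independent of $\tau$.

\begin{lem}\label{lem:rates}
We have
\begin{equation}\label{uniform}
\sup_{\tau\geq1}\sup_k\int\la l-k\ra^8\,\Sigma_\tau(k,l)\,\dd l<\infty,
\end{equation}
and for each $k$ the measures $\Sigma_\tau(k,l)\dd l$ converge weakly to $\Sigma(k,l)\dd l$.
\end{lem}

\begin{proof}
Put $R(\zeta)=(\fh-\zeta)^{-1}$, so that $\one_BR\one_B=(1+\one_BR_0V)^{-1}\one_BR_0\one_B$. By \eqref{regular}, the negative eigenvalues $\zeta_1,\zeta_2,\dots$ of $\fh$ do not accumulate at zero, so there are finitely many. Outside small discs around them, $\one_BR(\zeta)\one_B$ is bounded and continuous on $\operatorname{Im}\zeta\geq0$.

We claim that for $|\gamma|\leq4$ and $\operatorname{Im}\zeta>0$, uniformly in $k$,
\begin{equation}\label{Tbound}
\|(\nabla-\ii k)^\gamma T(\zeta)e_k\|\leq C\Big(1+\sum_i|\zeta-\zeta_i|^{-1}\Big).
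\end{equation}
Since $(\nabla-\ii k)e_k=0$, the left side involves only iterated commutators of $\nabla$ with $T(\zeta)$. By $[\nabla,R]=-R(\nabla V)R$, these are sums of products in which each resolvent stands between two derivatives of $V$ of order at least zero. This proves \eqref{Tbound} outside the discs, and on their full boundary circles. Inside a disc, multiply by $\zeta-\zeta_i$ to remove the simple pole and apply the maximum principle.

From \eqref{Theta} we compute, for $\zeta=E+\ii/\tau$,
\begin{equation}\label{laplace}
\int_0^\infty\ee^{\ii s(\zeta-E(k))}g_k(s)\,\dd s=\frac{\ii\,T(\zeta)e_k}{\zeta-E(k)} .
\end{equation}
The energy $E(k)\geq0$ stays at a positive distance from the $\zeta_i$. Plancherel's theorem in $E$ and \eqref{Tbound} therefore give
\[
\int_0^\tau\|(\nabla-\ii k)^\gamma g_k(s)\|^2\,\dd s\leq C\tau .
\]
By \eqref{kato}, $\|(\nabla-\ii k)^\gamma\Theta e_k\|^2\leq C\tau$. This is \eqref{uniform}, because
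\begin{equation}\label{spectral}
\int\phi(l)\,\Sigma_\tau(k,l)\,\dd l=\tau^{-1}\la\Theta e_k,\phi(p)\,\Theta e_k\ra .
\end{equation}

Now fix $k$ and put $g_\infty=T(E(k)+\ii0)e_k$. Removing the poles, write
\[
\frac{T(\zeta)e_k}{\zeta-E(k)}=\frac{g_\infty}{\zeta-E(k)}+\sum_i\frac{g^{(i)}}{\zeta-\zeta_i}+r(\zeta),
\]
where all terms are supported in $B$. The function $|\zeta-E(k)|\,\|r(\zeta)\|$ is bounded and tends to zero as $\zeta\to E(k)$. Hence $\int\|r(E+\ii/\tau)\|^2\dd E=o(\tau)$, and \eqref{laplace} gives
\[
\int_0^\tau\Big\|g_k(s)-g_\infty-\sum_i\ee^{\ii s(E(k)-\zeta_i)}g^{(i)}\Big\|^2\dd s=o(\tau).
\]
The integrals $\int_0^\tau\ee^{\ii s(\fh_0-\zeta_i)}g^{(i)}\dd s$ are bounded, since $\fh_0\geq0>\zeta_i$. Using \eqref{kato} again, we find that in $L^2$
\[
\Theta e_k=-\ii\int_0^\tau\ee^{\ii s(\fh_0-E(k))}g_\infty\,\dd s+o(\sqrt\tau).
\]
For bounded continuous $\phi$, the expression \eqref{spectral} is thus equal to
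\[
(2\pi)^{-3}\int\phi(l)\,|\la e_l,g_\infty\ra|^2\,\frac1\tau\Big|\int_0^\tau\ee^{\ii s(E(l)-E(k))}\dd s\Big|^2\dd l+o(1).
\]
The function $E\mapsto\int\phi(l)|\la e_l,g_\infty\ra|^2\delta(E(l)-E)\,\dd l$ is integrable, and in three dimensions it is continuous even at the thresholds. The Fej\'er kernel has mass $2\pi$, so the limit is $\int\phi(l)\Sigma(k,l)\,\dd l$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Q}]
Since $v'-v=v_*-v_*'=l-k$, we have
\[
\la v'\ra^{-4}\la v_*'\ra^{-4}\leq C\la l-k\ra^8\la v\ra^{-4}\la v_*\ra^{-4}.
\]
The bound \eqref{uniform} passes to the weak limit $\Sigma$, and the norm estimates follow. By density and bilinearity it remains to consider $f,g$ continuous and supported in $\{|x|+|v|\leq r\}$. We use $k$ as the variable of integration in place of $v_*$. The gain term becomes
\[
8\int\Big(\int\Sigma_\tau(k,l)f(x,v-k+l)\,g(x,v-k-l)\,\dd l\Big)\dd k .
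\]
The integrand vanishes unless $|l|\leq r$ and $|v-k|\leq r$. By \eqref{uniform}, the inner integral is therefore a compactly supported element of $X$ with norm $O(\la k\ra^{-4})$, uniformly in $\tau$. For fixed $k$ it converges uniformly in $(x,v)$, by Lemma \ref{lem:rates} and equicontinuity. Dominated convergence in $k$ gives convergence in $X$. The loss term is supported in $|v|,|k|\leq r$ and is treated in the same way.
\end{proof}

\section{Recovering the Boltzmann Equation}

Write $\mu_n,w_n,F_n$ for the objects attached to $Z^n$, and put
\[
S=P_\eps\Phi_h .
\]
Proposition \ref{prop:mean} says that, on average, $w_{n+1}$ is close to $S(w_n+hQ_\tau(w_n,w_n))$. Let $n_*$ be the first $n$ for which $Z^n$ is not good. By \eqref{initial}, $n_*\geq1$. In this section all times $nh$ and $mh$ lie in $[0,t_*]$, and
\[
\Lambda=\{z:\ |x|\leq\eps^{-1},\ |v|\leq2K\}.
\]
We first show that, up to the stopping time, $F_n$ satisfies a discrete form of the Boltzmann equation.

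\begin{prop}\label{prop:discrete}
Outside an event of negligible probability the following holds for all $n\leq n_*$. Every point of $Z^n$ satisfies $|x_j|\leq\frac12\eps^{-1}$ and $|v_j|\leq K$, and
\begin{equation}\label{discrete}
\sup_{z\in\Lambda}\,\la v\ra^4\Big|F_n-S^nF_0-h\sum_{r<n}S^{n-r}Q_\tau(F_r,F_r)\Big|\leq C\lambda^{-1}.
\end{equation}
\end{prop}

The natural equation is the one for $w_n$, but we control only its mollification $F_n$. The next lemma moves the mollifier into place.

\begin{lem}\label{lem:mollifier}
If $Z$ is good, then
\[
\|MS^mw-S^mF\|_{L^\infty}+\|MS^mQ_\tau(w,w)-S^mQ_\tau(F,F)\|_{L^\infty}\leq C\lambda^{-30}.
\]
\end{lem}

\begin{proof}
Put $g^u(x,v)=g(x,v-u)$. In this proof $\EE$ is the average over independent vectors $u,u'$ with density $G_{\eta^2}$. The collision operator commutes with translations in velocity, so
\[
MQ_\tau^\pm(w,w)-Q_\tau^\pm(F,F)=\EE\,Q_\tau^\pm(w^u,w^u-w^{u'}).
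\]
By \eqref{weak}, with a sum over the outgoing level of the second particle,
\begin{align*}
Q_\tau^+(f,g)(v)&=\iint\Sigma_\tau\big(\tfrac12(v_1-v_2),\,v-\tfrac12(v_1+v_2)\big)f(v_1)g(v_2)\,\dd v_1\dd v_2,\\
Q_\tau^-(f,g)(v)&=f(v)\iint\Sigma_\tau\big(\tfrac12(v-v_2),l\big)g(v_2)\,\dd l\,\dd v_2 .
\end{align*}
Also $|\nabla\Sigma_\tau(k,l)|\leq C\tau^5\la k\ra^{20}\la l\ra^{-16}$, by \eqref{crude} with $q=9$. At a negligible cost we may restrict to $|u|,|u'|\leq\lambda\eta$, and discard the Gaussian tail of $w$ in $|v|>2K$. Transfer the translation of the second argument to the kernel, and use $\int w\,\dd v\leq C$ and $\EE w^u=F\leq C$. This gives
\begin{equation}\label{moll}
\|MQ_\tau^\pm(w,w)-Q_\tau^\pm(F,F)\|_{L^\infty}\leq C\lambda\eta\,\tau^5K^{20}\leq C\lambda^{-34}.
\end{equation}

Now let $g$ be one of $w$ and $Q_\tau^\pm(w,w)$. Then $0\leq g\leq\eps^{-C}$, and $Mg\leq C$ by \eqref{moll} and Proposition \ref{prop:Q}. For $m\geq1$ and $t=mh$, Galilean invariance gives
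\[
(MS^mg-S^mMg)(x,v)=\EE\big[S^mg^u(x+tu,v)-S^mg^u(x,v)\big].
\]
Convolutions in $x$ commute with $\Phi_h$. Thus $S^m$ is the convolution in $x$ with $G_{m\eps}$, composed with a positive operator which preserves constants. If $|u|\leq\lambda\eta$, then
\[
\frac{t|u|}{\sqrt{m\eps}}=|u|\sqrt{t\tau}\leq C\lambda^2\eta,\qquad\text{so}\qquad|G_{m\eps}(\cdot+tu)-G_{m\eps}|\leq C\lambda^2\eta\,G_{2m\eps}.
\]
The other values of $u$ contribute negligibly. Since $\EE g^u=Mg\leq C$, we obtain $\|MS^mg-S^mMg\|_{L^\infty}\leq C\lambda^2\eta$. As $S$ is a contraction on $L^\infty$, this and \eqref{moll} prove the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:discrete}]
Outside an event of negligible probability, \eqref{jumps} holds at every step taken before $n_*$. There are at most $t_*/h$ steps, so the bound on the positions follows.

For the velocities, fix $j$ and condition on a good configuration $Z^r$. Let $\beta(v)$ be a component of $(v-v_j)\chi(|v-v_j|/\lambda^2)$, the same on every level. Both $\beta$ and $\beta^2$ are test functions with $\sigma=\infty$. In \eqref{mean1}, the term $\la\tilde b,W_j\ra$ vanishes for $b=\beta$ and is $O(\eps)$ for $b=\beta^2$. The collision term is $O(h)$ in both cases, by \eqref{weak}, \eqref{uniform} and $\int w\,\dd v\leq C$. Hence
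\[
|\EE\beta(v_j')|+\EE\beta(v_j')^2\leq Ch .
\]
The sum of these truncated increments, stopped at $n_*$, is thus a drift of size at most $C$ plus a martingale. The martingale has increments at most $4\lambda^2$ and total conditional variance at most $C$. By Freedman's inequality \cite{Freedman}, the probability that its modulus ever reaches $K/10$ is at most
\[
2\exp\Big(-\frac{(K/10)^2}{2C+8\lambda^2K/10}\Big)\leq2\ee^{-c\lambda}
\]
for some $c>0$. Under \eqref{jumps} the truncated increments are the true ones. A union bound over particles and components gives $|v_j|\leq K$ up to and including time $n_*$.

We turn to \eqref{discrete}. For a point $z$ and $m\geq0$, define $b_{m,z}=P_{\eps/2}(S^*)^mM\delta_z$, where $S^*=\Phi_{-h}P_\eps$. By \eqref{btilde},
\begin{equation}\label{duality}
\la b_{m,z},\mu_{r+1}\ra=MS^mw_{r+1}(z),\qquad\la\tilde b_{m,z},g\ra=MS^{m+1}g(z).
\end{equation}
The function $b_{m,z}$ is a Gaussian probability density on one level. With $t=mh$, its covariance is the following quadratic form in the variables $(\xi,\nu)$ dual to $(x,v)$:
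\[
\eta^2|\nu-t\xi|^2+\eps\sum_{i=1}^m\big(|\xi|^2+|\nu-ih\xi|^2\big)+\frac\eps2\big(|\xi|^2+|\nu|^2\big).
\]
We have $|\nu-t\xi|^2\geq\frac12|\nu|^2-t^2|\xi|^2$ and $\eta^2t^2=\eta^2t\tau\,m\eps\leq\frac12m\eps$. So the form is at least $\sigma_m^2|\xi|^2+\frac12\eta^2|\nu|^2$, where $\sigma_m^2=\frac12(m+1)\eps$. Consequently $b_{m,z}$ is an average of translates of $G_{\sigma_m^2}(x)G_{\eta^2/2}(v)$. Each of these is $\sigma_m^{-3}$ times a test function with $\sigma=\sigma_m$.

For $r<n$ put $m=n-1-r$ and
\[
d_r=\one[r<n_*]\Big(\la b_{m,z},\mu_{r+1}\ra-\la\tilde b_{m,z},w_r+hQ_\tau(w_r,w_r)\ra\Big),\qquad\mathcal R_n(z)=\sum_{r<n}d_r .
\]
If $n\leq n_*$, then by \eqref{duality} the sum telescopes to
\begin{equation}\label{telescope}
\mathcal R_n=F_n-MS^nw_0-h\sum_{r<n}MS^{n-r}Q_\tau(w_r,w_r).
\end{equation}
Let $\EE_r$ be the expectation given $Z^0,\dots,Z^r$. Propositions \ref{prop:mean} and \ref{prop:moments} and Minkowski's inequality give
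\[
\EE_rd_r\prec\eps^{3/2},\qquad\|d_r-\EE_rd_r\|_{L^{2q}}\prec\eps^{3/4}+\eps^{1/4}(m+1)^{-3/4}.
\]
Burkholder's inequality \cite{Burkholder} bounds the $L^{2q}$ norm of a martingale by $C_q$ times the $\ell^2$ norm of the sequence of $L^{2q}$ norms of its increments. There are at most $t_*/\eps$ increments, and $\sum_m(m+1)^{-3/2}$ converges. Hence
\[
\|\mathcal R_n(z)\|_{L^{2q}}\prec\eps^{1/4}\qquad\text{for every }q .
\]
The measures $\mu_{r+1}$, $w_r$ and $Q_\tau^\pm(w_r,w_r)$ have bounded mass for $r<n_*$, so $\mathcal R_n$ is Lipschitz in $z$ with a deterministic constant $\eps^{-C}$. Apply Markov's inequality on a net of $\Lambda$ of polynomial size, and for every $n$. Outside an event of negligible probability we obtain $|\mathcal R_n|\leq\eps^{1/6}$ on $\Lambda$ for all $n$. Since $\la v\ra^4\leq C\lambda^{12}$ on $\Lambda$, equation \eqref{telescope} and Lemma \ref{lem:mollifier} give \eqref{discrete}.
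\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem}]
The operator $S^m$ is $\Phi_{mh}$ followed by convolution with a centred Gaussian of covariance $O(1/\tau)$. The $S^m$ are therefore uniformly bounded on $X$. Translations and free transport are strongly continuous on $X$, so
\[
\max_{mh\leq t_*}\|(S^m-\Phi_{mh})g\|_X\to0
\]
uniformly for $g$ in compact sets. The solution satisfies
\[
f(t)=\Phi_tf(0)+\int_0^t\Phi_{t-s}Q(f(s),f(s))\,\dd s,
\]
and its range is compact in $X$. Replacing the integral by a Riemann sum and using Proposition \ref{prop:Q}, we find that
\begin{equation}\label{fdiscrete}
\max_{nh\leq t_*}\Big\|f(nh)-S^nf(0)-h\sum_{r<n}S^{n-r}Q_\tau\big(f(rh),f(rh)\big)\Big\|_X\to0 .
\end{equation}

We work outside the exceptional event of Proposition \ref{prop:discrete}, and put $\alpha_n=\|F_n-f(nh)\|_X$ for $n\leq n_*$. Outside $\Lambda$, the function $\la v\ra^4F_n$ is negligible, and $\la v\ra^4f(nh)$ tends to zero uniformly by compactness. On $\Lambda$ we compare \eqref{discrete} with \eqref{fdiscrete}. For $r<n_*$ the norm $\|F_r\|_X$ is bounded by \eqref{good}, so Proposition \ref{prop:Q} gives
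\[
\alpha_n\leq C\alpha_0+Ch\sum_{r<n}\alpha_r+o(1).
\]
Here $C$ is independent of $\eps$ and $\tau$, and the $o(1)$ term is deterministic. By Gronwall's inequality,
\[
\alpha_n\leq\kappa_\eps:=\ee^{Ct_*}\big(C\alpha_0+o(1)\big)\qquad\text{for }n\leq\min\{n_*,t_*/h\},
\]
and $\kappa_\eps\to0$ by \eqref{initial}.

Suppose that $n_*h\leq t_*$. Then $\alpha_{n_*}\leq1$, and by Proposition \ref{prop:discrete} all velocities in $Z^{n_*}$ are at most $K$. So $Z^{n_*}$ is good, which contradicts the definition of $n_*$. Hence $n_*h>t_*$, and \eqref{main} follows.

Finally, since $\rho_n=\EE|\psi_{Z^n}\ra\la\psi_{Z^n}|$, the first term in \eqref{chaos} equals
\[
\EE\prod_{i=1}^s\la b_i,w_n\ra+O(\eps^2),
\]
where the error comes from coinciding indices. The mass of $w_n$ is $\eps^2N=O(1)$. Thus each $\la b_i,w_n\ra$ is bounded and equals $\la b_i,F_n\ra+O(\eta)$, and \eqref{chaos} follows from \eqref{main}.
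\end{proof}

\begin{thebibliography}{99}

\bibitem{Agmon} S. Agmon, Spectral properties of Schr\"odinger operators and scattering theory, Ann. Scuola Norm. Sup. Pisa (4) 2 (1975), 151--218.

\bibitem{BCEP} D. Benedetto, F. Castella, R. Esposito and M. Pulvirenti, Some considerations on the derivation of the nonlinear quantum Boltzmann equation II: the low density regime, J. Stat. Phys. 124 (2006), 951--996.

\bibitem{BCEP2} D. Benedetto, F. Castella, R. Esposito and M. Pulvirenti, From the $N$-body Schr\"odinger equation to the quantum Boltzmann equation: a term-by-term convergence result in the weak coupling regime, Comm. Math. Phys. 277 (2008), 1--44.

\bibitem{Burkholder} D. L. Burkholder, Distribution function inequalities for martingales, Ann. Probab. 1 (1973), 19--42.

\bibitem{CDPP} S. Caprino, A. De Masi, E. Presutti and M. Pulvirenti, A derivation of the Broadwell equation, Comm. Math. Phys. 135 (1991), 443--465.

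\bibitem{CardenasChen} E. C\'ardenas and T. Chen, Quantum Boltzmann dynamics and bosonized particle-hole interactions in fermion gases, arXiv:2306.03300.

\bibitem{Castella} F. Castella, From the von Neumann equation to the quantum Boltzmann equation in a deterministic framework, J. Stat. Phys. 104 (2001), 387--447.

\bibitem{ChenHott} T. Chen and M. Hott, On the emergence of quantum Boltzmann fluctuation dynamics near a Bose--Einstein condensate, arXiv:2106.03825.

\bibitem{ChenHolmer} X. Chen and J. Holmer, The derivation of the Boltzmann equation from quantum many-body dynamics, arXiv:2312.08239.

\bibitem{CT} J.-M. Combes and L. Thomas, Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators, Comm. Math. Phys. 34 (1973), 251--270.

\bibitem{DHM} Y. Deng, Z. Hani and X. Ma, Long time derivation of the Boltzmann equation from hard sphere dynamics, arXiv:2408.07818.

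\bibitem{DJW} Y. Deng, N. Jiang and Y. Wu, Long time derivation of the Boltzmann equation from dynamics of short-range potentials, arXiv:2611.20208.

\bibitem{EngErdos} D. Eng and L. Erd\H os, The linear Boltzmann equation as the low density limit of a random Schr\"odinger equation, Rev. Math. Phys. 17 (2005), 669--743.

\bibitem{ESY} L. Erd\H os, M. Salmhofer and H.-T. Yau, On the quantum Boltzmann equation, J. Stat. Phys. 116 (2004), 367--380.

\bibitem{Freedman} D. A. Freedman, On tail probabilities for martingales, Ann. Probab. 3 (1975), 100--118.

\bibitem{Griffin} J. Griffin, Derivation of the linear Boltzmann equation from the damped quantum Lorentz gas with a general scatterer configuration, arXiv preprint (2022).

\bibitem{Kato} T. Kato, Wave operators and similarity for some non-selfadjoint operators, Math. Ann. 162 (1966), 258--279.

\bibitem{Lanford} O. E. Lanford, Time evolution of large classical systems, in: Dynamical Systems, Theory and Applications, Lecture Notes in Physics 38, Springer, 1975, 1--111.

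\bibitem{LR} E. H. Lieb and D. W. Robinson, The finite group velocity of quantum spin systems, Comm. Math. Phys. 28 (1972), 251--257.

\bibitem{MNST} P. S. Madsen, P. T. Nam, H. Spohn and M.-B. Tran, On the asymptotic behavior at the kinetic time of a weakly interacting Fermi gas, arXiv:2605.13499.

\bibitem{OVY} S. Olla, S. R. S. Varadhan and H.-T. Yau, Hydrodynamical limit for a Hamiltonian system with weak noise, Comm. Math. Phys. 155 (1993), 523--560.

\bibitem{OpenAI} OpenAI, The Boltzmann--Grad limit for stable radial potentials on regular kinetic intervals, preprint (2026), github.com/openai/math.

\bibitem{Pauli} W. Pauli, \"Uber das $H$-Theorem vom Anwachsen der Entropie vom Standpunkt der neuen Quantenmechanik, in: Probleme der modernen Physik, Hirzel, 1928, 30--45.

\bibitem{Rezakhanlou} F. Rezakhanlou, Boltzmann--Grad limits for stochastic hard sphere models, Comm. Math. Phys. 248 (2004), 553--637.

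\bibitem{Spohn} H. Spohn, Kinetic equations for quantum many-particle systems, arXiv:0706.0807.

\bibitem{WCU} C. S. Wang Chang and G. E. Uhlenbeck, Transport phenomena in polyatomic gases, Report CM-681, University of Michigan, 1951.

\end{thebibliography}

\end{document}
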